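\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\bS}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sA}{\mathsf A}
\newcommand{\sU}{\mathsf U}
\newcommand{\sV}{\mathsf V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\dv}{div}

\title[Super-rough dimers]{Super-rough dimers in a Brownian environment:\\ the squared logarithm and its exact amplitude}
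\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Planar dimer models with independent random weights are expected to be super-rough: the logarithm in the covariance of the Gaussian free field should be replaced by its square. We prove this law, in the form of sharp two-sided large deviation estimates, for the bead model (the semi-discrete limit of honeycomb dimers) in a Brownian environment. Let the size of the system tend to infinity first and the ratio $H/r$ tend to zero afterwards. The averaged probability that a height difference at distance $r$ exceeds its typical value by $H$ is then $\exp(-H^2/2V)$ with $4\pi^2V\sim\cA\log^2(r/H)$. In a typical fixed environment one has $4\pi^2V\sim4(1-\tau)\log(r/H)$ instead, with an explicit $\tau\in(0,1)$. We show that $\cA=2\tau^2(1-\tau/2)^2$ for all slopes and all strengths of the disorder. This agrees with the two-loop prediction for the Cardy--Ostlund glass. The proof rests on the exact law of the random spectral curve.
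\end{abstract}

\keywords{dimer model, quenched disorder, super-roughness, Harnack curves, Monge--Amp\`ere equation}
\subjclass[2020]{82B44, 82B20, 60F10, 35J96}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{General context}
This paper concerns the limits of Gaussian free field (GFF) universality in the planar dimer model. Since the work of Kenyon \cite{Ken}, the GFF has been identified as the limit of height fluctuations in many settings with periodic weights; see \cite{BGG,Hua} for recent results. The theory of t-embeddings of Chelkak, Laslier and Russkikh \cite{CLR} (see also \cite{KLRR}) was designed for irregular weighted graphs, with random ones as a long-term goal. When its hypotheses hold, it produces the GFF with a normalization that does not depend on the weights. One is led to ask what happens for the most basic irregular weights, namely independent ones.

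The answer expected in physics is that neither the normalization nor the GFF survives. Dimers with independent weights should belong to the glass phase of Cardy and Ostlund \cite{CO}, see \cite{ZLH}, and Toner and DiVincenzo \cite{TD} predicted that this phase is \emph{super-rough}. Denote by $V_{\rm th}$ the variance of a height difference at distance $r$ in a fixed environment, and by $V$ its variance with the randomness of the environment included. The prediction reads
\begin{equation}\label{eq:pred}
4\pi^2V_{\rm th}\sim4(1-\tau)\log r,\qquad 4\pi^2V\sim\cA(\tau)\log^2r .
\end{equation}
The first relation defines the reduced temperature $\tau$, the value $\tau=0$ corresponds to the usual dimer GFF, and the function $\cA$ should be universal.

This function has been debated for a long time. Its one-loop value is $2\tau^2$ \cite{CLD}. A free-fermion computation translates into $2\tau^2(1-\tau)^2$ \cite{LDS}. This is contradicted by the two-loop result $2\tau^2-2\tau^3+O(\tau^4)$ of \cite{PRLSW,RLW}, which matches simulations of random dimers up to $\tau\approx0.5$. As one of various possible guesses compatible with two loops, the expression $2\tau^2(1-\tau/2)^2$ is plotted in \cite{PRLSW}.

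On the rigorous side, Duits and Van Peski \cite{DVP} found an integrable family of Gamma weights on the Aztec diamond, computed its free energy and determined the order of fluctuations of its turning points. Layered disorder, which belongs to a different class, is treated in \cite{BPZ,MT}. We know of no published proof of the squared logarithm in \eqref{eq:pred}. Below we prove both relations \eqref{eq:pred} for a semi-discrete dimer model, with the variances read off from Gaussian tails, and find that the guess of \cite{PRLSW} is exact.

\subsection{Basic concepts}
Let $n\ge2$ be an integer and $T>0$. A \emph{height function} is a map $h:\R\times\Z\to\Z$, considered up to additive constants, that is nondecreasing and right-continuous in $t$, has unit jumps, and satisfies
\[
\eta_i(t):=h(t,i)-h(t,i-1)\in\{0,1\}.
\]
It is \emph{periodic} if $h(t+T,i)=h(t,i)+m$ and $h(t,i+n)=h(t,i)+k$ for some $m,k$. The jumps of $h$ are called \emph{beads}. The reference measure on height functions is the counting measure on $\eta(0)$ times the Lebesgue measure on the ordered positions of the beads on each line $(0,T)\times\{i\}$. This is the bead model, a limit of the honeycomb dimer model \cite{Bou}.

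Given $\beta>0$ and independent standard Brownian motions $B_1,\dots,B_n$ (the \emph{environment}), the \emph{weight} of a set of height functions is the integral over this set of $e^{W(\eta)}$, where
\[
W(\eta):=\beta\sum_{i=1}^n\int_0^T\eta_i(t)\,dB_i(t).
\]
The occupied sites thus form $k$ non-intersecting O'Connell--Yor polymers \cite{OY}. Let $\cZ_{m,k}$ be the total weight of height functions with periods $(m,k)$, and put $\cZ(x,y):=\sum\cZ_{m,k}e^{mx+ky}$.

In asymptotic statements we take $n=T=N$. A \emph{profile} is a function on $\R^2$, up to constants, whose gradient is a $\Z^2$-periodic measure. Profiles converge if their gradients converge weakly, and integrals in $x$ are taken over $[0,1)^2$. We associate to $h$ the profile $f_h(x):=N^{-1}h(Nx)$, interpolated linearly in the second variable. Its slopes lie in the closure of $\bS:=(0,\infty)\times(0,1)$.

\subsection{The spectral curve and the surface tension}
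Let $R(x,y)$ be the Ronkin function of the entire function
\[
P(z,w):=\sum\nolimits_{m,k}(-1)^{m+k+mk}\cZ_{m,k}z^mw^k,
\]
that is, the mean of $\log|P|$ over the torus $|z|=e^x$, $|w|=e^y$. Stars denote Legendre transforms and $\MA$ stands for the Monge--Amp\`ere measure. Our main tool is the following exact result.

\begin{theorem}\label{thm:curve}
(i) On $(0,\infty)\times(0,n)$ one has
\begin{equation}\label{eq:MA}
\MA(R^*)=\pi^2\,\mathrm{Leb}+\sum\nolimits_{m,k}a_{m,k}\,\delta_{(m,k)},
\end{equation}
where the $a_{m,k}$ are independent exponential variables with means $\beta^2T/m$.

(ii) Almost surely, $N^{-2}\log\cZ(Nb)$ converges to a deterministic function $\bar\Phi(b)$. The surface tension $\bar\sigma:=\bar\Phi^*$ is smooth in $\bS$ and
\[
\det D^2\bar\sigma(s)=\pi^2+\alpha(s),\qquad\alpha(s):=\beta^2/s_1 .
\]
\end{theorem}

Geometrically, the $a_{m,k}$ are the areas of the holes of the amoeba of $P$.

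\subsection{The squared logarithm}
Fix a slope $s_0\in\bS$ and set $b_0:=\nabla\bar\sigma(s_0)$. Let $\mu_N$ be the random probability measure on periodic height functions proportional to $e^{Nb_0\cdot(m,k)}$ times the weight. Denote
\[
\sA:=D^2\bar\sigma(s_0),\qquad\kappa:=\sqrt{\pi^2+\alpha(s_0)},\qquad\tau:=1-\pi/\kappa .
\]
We measure slopes with the scalar product $\langle u,v\rangle:=\kappa^{-1}\sA u\cdot v$, which has determinant one. We write $p_N\approx e^{-N^2I(\eps)}$ if both the lower and the upper limits of $-N^{-2}\log p_N$ as $N\to\infty$ are equal to $(1+o(1))I(\eps)$ as $\eps\to0$.

\begin{theorem}\label{thm:main}
Let $\beta>0$, $s_0\in\bS$ and $c_0\in(0,1)$. Let the points $x,y$, which may depend on $\eps$, be at a distance $r\in[\eps^{c_0},\frac14]$ from each other, and put
\[
D:=f_h(y)-f_h(x)-s_0\cdot(y-x).
\]
(i) Almost surely, $\mu_N(D\ge\eps)\approx\exp(-N^2\eps^2/2V_{\rm th})$, where
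\[
4\pi^2V_{\rm th}=4(1-\tau)\log(r/\eps).
\]
(ii) One has $\E\mu_N(D\ge\eps)\approx\exp(-N^2\eps^2/2V)$, where
\[
4\pi^2V=\cA(\tau)\log^2(r/\eps),\qquad\cA(\tau)=2\tau^2(1-\tau/2)^2 .
\]
(iii) If instead $D=\int\langle\nabla G,\nabla f_h\rangle$ for a fixed nonconstant smooth periodic function $G$, the same asymptotics hold with
\[
V_{\rm th}=\frac{1-\tau}{\pi}\,\|\nabla G\|_2^2,\qquad V=\frac{\cA(\tau)}{2\pi}\,\|\nabla G\|_2^2\,\log\frac1\eps .
\]
\end{theorem}

Let us comment on this statement.
{\renewcommand{\theenumi}{\Roman{enumi}}
\begin{enumerate}
\item Nothing is assumed about the strength of the disorder: $\tau$ runs over $(0,1)$ as $\beta$ runs over $(0,\infty)$. Part (iii) is the Fourier form of \eqref{eq:pred}, and its constant agrees with \cite[Eq.~(18)]{PRLSW}. It shows that the averaged model has no GFF-type tail bound, whatever constant one allows.
\item The deviations in (ii) are produced by the environment. The proof gives the same asymptotics for $\P\big(\mu_N(D\ge\eps)>\frac12\big)$.
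\item The order of limits matters. We treat deviations of size $\eps N$, and we do \emph{not} prove \eqref{eq:pred} for second moments. Nor do we treat lattice dimers with a general law of the weights.
\end{enumerate}}

By \eqref{eq:MA}, $\nabla R^*$ is the optimal transport map from a measure with independent random atoms to the Lebesgue measure. One of the two logarithms in \eqref{eq:pred} is therefore the logarithm of the Ajtai--Koml\'os--Tusn\'ady matching theorem \cite{AKT}, arising in the plane of slopes. The other one comes from the Green function in real space.

Section~\ref{sec:setup} collects the facts on spectral curves that we need, and Section~\ref{sec:action} proves Theorem~\ref{thm:curve}(i). Section~\ref{sec:VP} contains a variational principle valid in atypical environments. In Section~\ref{sec:reg} we study how much a surface tension can change at a given probabilistic cost. Theorem~\ref{thm:main} is proved in Section~\ref{sec:LD}.

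\section{The setup of spectral curves}\label{sec:setup}

\subsection{The honeycomb lattice}
Let $M$ be coprime to $n$ and let $X(t,i)>0$ be a function on $\Z^2$ with periods $M$ and $n$. Denote by $\sU,\sV$ the shifts $t\mapsto t+1$ and $i\mapsto i+1$. Then $\sU-X-\sV$ is a Kasteleyn operator on the honeycomb lattice with weights $1,X,1$. On functions with $\sV^n\psi=z\psi$, the equation
\begin{equation}\label{eq:K}
(\sU-X-\sV)\psi=0
\end{equation}
has the monodromy $\mathsf L(z)=\prod_t(X(t,\cdot)+\sV)$. In the coordinates $\psi(0,0),\dots,\psi(0,n-1)$, this matrix is polynomial in $z$. Put $P_X(z,w):=\det(1-w\mathsf L(z))$ and write $\lambda=1/w$ for the eigenvalue.

By the Lindstr\"om--Gessel--Viennot formula, the coefficient of $z^mw^k$ in $P_X$ is $(-1)^{m+k+mk}$ times the total weight of periodic families of $k$ disjoint paths making $nm$ jumps. Here a path collects the factor $X$ whenever it does not jump. The Newton polygon is the triangle with vertices $(0,0)$, $(0,n)$, $(M,n)$, and has $g=\frac12(n-1)(M-1)$ interior lattice points. The boundary coefficients depend only on the products $\prod_tX(t,i)$ and $c_t^n:=\prod_iX(t,i)$. We call a level set of these products a \emph{leaf}; it is an affine space of dimension $2g$ in the coordinates $\log X$.

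The eigenvalue $\lambda$ vanishes at $z=(-c_t)^n$. The compactified curve $\Sigma=\{P_X=0\}$ has a single point with $z=\infty$. Since $\sV^M$ has simple spectrum, perturbation theory gives, near this point,
\begin{equation}\label{eq:infty}
\log\lambda=M\log\xi+\frac1{n\xi}\sum X+O(\xi^{-2}),\qquad\xi:=z^{1/n}.
\end{equation}

We use the following results from \cite{KOS,KO,MR}, which express that $\Sigma$ is a Harnack curve.
\begin{itemize}
\item[(H1)] The Ronkin function $R_X$ is the free energy per fundamental domain. In particular, $|R_X-R_{X'}|\le\sum|\log X-\log X'|$.
\item[(H2)] Each torus $|z|=e^x$, $|w|=e^y$ meets $\Sigma$ in at most two points. They are conjugate, and the intersection is transversal if they are distinct.
\item[(H3)] Inside the triangle, $R_X^*$ satisfies \eqref{eq:MA}, where $a_j\ge0$ is the area of the hole of the amoeba on which $\nabla R_X=j$.
\item[(H4)] On a generic leaf, $\Sigma$ is smooth if and only if all $a_j$ are positive. The boundaries $A_j$ of the holes then form a system of $A$-cycles. A component $\Sigma^+$ of the non-real part of $\Sigma$ projects bijectively onto the interior of the amoeba, where $R_X$ is smooth and strictly convex, and $\pi\nabla R_X=(\arg\lambda,\arg z)$.
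\end{itemize}

\subsection{Passage to the bead model}\label{sub:passage}
Suppose that $M\to\infty$ and that the sums $\sum_{t'\le tM/T}\log X(t',i)$ converge uniformly to $\beta B_i(t)$. The coefficients of $P_X((T/M)^nz,w)$ are Riemann sums for those of $P$, and are bounded by $C^{m+1}/(nm)!$. Hence these polynomials converge to $P$ locally uniformly, and their Ronkin functions converge to $R$. In particular, by (H1), $R(x,y)$ is a $\beta\sqrt{nT}$-Lipschitz function of the environment in the Cameron--Martin norm.

\begin{lemma}\label{lem:ronkin}
For every $p\in\R^2$,
\[
0\le R(p)\le\log\cZ(p)\le R(p)+5+\sum_{l=1,2}\int_0^\infty\!\!e^{-u}\big(R(p+ue_l)+R(p-ue_l)-2R(p)\big)du .
\]
\end{lemma}

\begin{proof}
The first two inequalities follow from $P(z,0)=1$ and $|P|\le\cZ$. It suffices to prove the last one on the lattice, since the bound $\log\cZ\le C(1+|y|+e^{x/n})$ is uniform in $M$.

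Fix $z$ with $|z|=e^x$ and let $w_l$ be the roots of $P_X(z,\cdot)$. For $|w|=e^y$, the value $\log|P_X(z,w)|$ exceeds its mean over $\arg w$ by at most
\[
\sum_le^{-|y-\log|w_l||}=\int_0^\infty e^{-u}\,\#\{l:|y-\log|w_l||<u\}\,du .
\]
By (H2), the number of roots in a disc $|w|<e^{y'}$ varies by at most one with $\arg z$, and its mean is $\partial_yR_X(x,y')$. Integrating by parts, we bound the last display by $2$ plus the term $l=2$ of the statement. The same argument applies to the variable $z$. Finally, $\cZ(x,y)\le2\max|P(\pm e^x,\pm e^y)|$.
\end{proof}

Let $R_\infty(d):=\lim_{l\to\infty}R(ld)/l$. Convexity gives $R(p+ld)\le R(p)+lR_\infty(d)$, so the lemma yields $\log\cZ(ld)\le C+4lR_\infty(d)-3R(ld)$. Thus $R$ and $\log\cZ$ have the same recession function, and $R^*$ is finite on $(0,\infty)\times(0,n)$. On this set the lattice Legendre transforms converge locally uniformly, and their Monge--Amp\`ere measures converge weakly. This proves the identity \eqref{eq:MA} and shows that each $a_{m,k}$ is the limit of the corresponding lattice area.

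\section{Hole areas as action variables}\label{sec:action}

We determine the law of the areas by approximating the Brownian environment with Gamma weights. In the coordinates $\log X$, their density is an exponential function of
\[
S(X):=\sum(X-1-\log X),
\]
which by \eqref{eq:infty} depends only on the curve. So we need to find the image of the Lebesgue measure under the map $X\mapsto a=(a_j)$, and the derivatives $\partial S/\partial a_j$.

\subsection{The Liouville measure}
Dimers on a torus form an integrable system \cite{GK}. The description of action variables as periods goes back to \cite{FM}, the areas of the holes are used as coordinates in \cite{KO}, and the spectral transform is shown to be Poisson for the standard triangle in \cite{GI}. We give a direct proof of the statement we need.

\begin{proposition}\label{prop:liouville}
On almost every leaf, the set where all $a_j>0$ has full measure. It is a finite union of open pieces, on each of which $P_X$ is a smooth function of $a$ and the image of the Lebesgue measure is a multiple of the Lebesgue measure on $(0,\infty)^g$.
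\end{proposition}

\begin{proof}
The interior coefficients of $P_X$ are independent functions on a generic leaf \cite[Theorem~1.2]{GK}. Hence almost every curve is smooth, which gives the first claim.

Let $\Pi:=(\sV-1)(1-\sU)(\sU-\sV)^{-1}$ act on periodic functions and annihilate constants. It is well defined because $M$ and $n$ are coprime. It is antisymmetric, and its kernel is spanned by the functions of $t$ alone and of $i$ alone. So $\Pi$ defines a constant symplectic structure on each leaf, whose Liouville measure is a multiple of the Lebesgue measure.

Fix a generic point $p_0=(z_0,\lambda_0)\in\Sigma$. Let $\psi_0$ be the corresponding solution of \eqref{eq:K}, and let $\psi_0^*$ solve the transposed equation with the inverse multipliers. Normalize them by $\sum_{i=0}^{n-1}\psi_0^*(-1,i)\psi_0(0,i)=1$. The gradient of $\log\lambda_0$ with respect to $\log X$, at fixed $z_0$, is then $q:=X\psi_0^*\psi_0$. For every solution $\psi$ of \eqref{eq:K}, the equations
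\[
(1-\sV)\Omega=(\sU^{-1}\psi_0^*)\psi,\qquad(1-\sU)\Omega=(\sV^{-1}\psi_0^*)\psi
\]
are compatible and imply $(\sU-\sV)\Omega=X\psi_0^*\psi$. (The function $\Omega$ is the primitive of a product of two discrete holomorphic functions, as in \cite[Section~3.2]{CLR}.) Taking $\psi=\psi_0$, we find $\Pi q=(\sV-1)[(\sV^{-1}\psi_0^*)\psi_0]$. For general $\psi$, substitution gives
\begin{equation}\label{eq:sym}
(\sU-X-\sV)(\psi_0\Omega)=\big(\sV\psi_0\cdot\sU^{-1}\psi_0^*-\sU\psi_0\cdot\sV^{-1}\psi_0^*\big)\psi=X\,(\Pi q)\,\psi .
\end{equation}
This is the squared eigenfunction symmetry of soliton theory.

If $\psi$ corresponds to a point $p=(z,\lambda)\in\Sigma$, we can take
\[
\Omega=(1-z/z_0)^{-1}\sum\nolimits_{l=0}^{n-1}\sV^l\big[(\sU^{-1}\psi_0^*)\psi\big].
\]
Then $\psi_0\Omega$ has the same multipliers as $\psi$. By \eqref{eq:sym}, the variation $\delta\log X=\Pi q$ preserves $\Sigma$ and changes $\psi$ by $\psi_0\Omega$, up to a multiple of $\psi$. Among the points with $z=z_0$, only $p_0$ is a pole of $\Omega$, because left and right eigenvectors with different eigenvalues are orthogonal.

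Normalize the vector $(\psi(0,i))_{0\le i<n}$ to be locally holomorphic and nonzero on $\Sigma\setminus\{\infty\}$, and let $\mathcal D$ be the divisor of zeros of $\psi(0,0)$. Consider the meromorphic function $(\psi_0\Omega/\psi)(0,0)$ of $p$. At $\mathcal D$ it has the polar parts of $\delta\log\psi(0,0)$. Near $p_0$ it equals $(1-z/z_0)^{-1}+O(1)$. It is regular elsewhere, including at infinity, where $\psi(0,l)/\psi(0,0)\sim\xi^l$. For each holomorphic differential $\omega$, the residue theorem now gives
\[
\delta\sum\nolimits_{p\in\mathcal D}\int^p\omega=-\frac{\omega}{d\log z}(p_0).
\]

On the other hand, with a suitable orientation of $A_j$, every variation of $X$ satisfies
\begin{equation}\label{eq:da}
\delta a_j=\oint_{A_j}\delta\log\lambda\;d\log z .
\end{equation}
Integrating over $p_0$, we see that the Hamiltonian flow of $a_j$ preserves $\Sigma$ and moves the Abel image of $\mathcal D$ with constant velocity, equal to minus the $j$-th $A$-period. Hence the $a_j$ commute and $a$ is a submersion. Moreover, a compact component of a fibre of $a$ is an orbit of these flows. It covers the torus $\R^g/\Z^g$, and its Liouville volume is the degree of this covering.

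The map $a$ is proper. Indeed, the boundary values of $R_X^*$ are fixed on a leaf, so a bound on $\sum a_j$ gives a bound on $R_X^*$ by Alexandrov's maximum principle. This bounds the Mahler measure $R_X(0,0)$, hence the coefficients of $P_X$, hence $S(X)$. Thus $a$ is a fibre bundle over $(0,\infty)^g$, and the pieces are its connected components. On each of them the volume of the fibre is continuous and integer, so it is constant.
\end{proof}

\subsection{Frequencies}
The next lemma is an analogue of the classical expression of the momentum of a periodic KdV field as a linear function of the actions.

\begin{lemma}\label{lem:freq}
One always has $\partial S/\partial a_j\ge0$. If $n$ and $j=(m,k)$ are fixed, $M\to\infty$ and $S(X)$ stays bounded, then $M\,\partial S/\partial a_j\to m$.
\end{lemma}

\begin{proof}
By (H4), the coordinate $\xi$ maps $\Sigma^+$ conformally onto the upper half-plane $\HH$ with slits $I_{m',k'}$ on the rays $\arg\xi=\pi k'/n$. The slits with $m'=0$ start at the origin, and the others correspond to the holes. The function $\phi:=\Im\log\lambda$ is nondecreasing along every ray and equals $\pi m'$ on $I_{m',k'}$. On the real axis it equals $\pi\#\{t:\xi<-c_t\}$. It has zero flux around each hole, since $\log|\lambda|$ is single-valued, and so does $\arg\xi$. Note that the maximum principle extends across slits on which a harmonic function is constant and has zero flux.

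The differential $\partial_{a_j}\!\log\lambda\,d\log z$ is holomorphic and real. Let $u$ be the imaginary part of its primitive, vanishing on the real axis and on the slits $I_{0,k'}$. It is constant on the other slits. By \eqref{eq:da}, it has a unit source at $I_j$ and zero flux around all other holes. So $u>0$. Formula \eqref{eq:infty} and Green's identity for $u$ and $\phi$ give
\begin{equation}\label{eq:green}
u(\xi)=\frac{\partial S}{\partial a_j}\Im\frac{-1}{\xi}+O(|\xi|^{-2}),\qquad m=\sum_{t=1}^M\int_{-\infty}^{-c_t}\partial_\perp u\,d\xi,
\end{equation}
where $\partial_\perp$ is the inner normal derivative. This proves the first claim. For the second, we show that a multiple of $u$ converges to $\Im(-1/\xi)$.

\emph{Step 1: convergence of $\phi$.} Since $S$ is bounded, $\sum|\log X|=O(\sqrt M)$. By (H1), $M^{-1}R_X(x,My)$ converges uniformly to the same expression for $X\equiv1$, which does not depend on $M$ and corresponds to $\lambda=(1+\xi)^M$. Gradients of convex functions converge, so $M^{-1}\log\lambda\to\log(1+\xi)$ locally uniformly in $\HH$. In particular, $I_j$ and the $I_{0,k'}$ shrink to the origin. The map $\log\lambda$ is injective by (H4), so the Dirichlet integral of $\phi$ over a set is the area of the image of this set. Consequently, $\phi/M\to\arg(1+\xi)$ strongly in $H^1_{\rm loc}(\HH)$.

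Write a test function $\chi\in C_c^\infty(\HH)$ as $F(\arg\xi,\arg(1+\xi))$. The functions $\chi_M:=F(\arg\xi,\phi/M)$ are constant on all slits, are supported in a common compact set, and converge to $\chi$ in $H^1$.

\emph{Step 2: convergence of $u$.} Put $\hat u:=u/u(e^{i\pi/2n})$. Along a subsequence, in each of the $n$ sectors between the rays, $\hat u$ converges to a harmonic function or to $+\infty$. Call the limit $U$. The truncation $\min(\hat u,K)$ is weakly superharmonic when tested against functions that are constant on slits. Caccioppoli's inequality with the cutoffs $\chi_M$ bounds it in $H^1_{\rm loc}$. By Step 1, $\min(U,K)$ is superharmonic in the whole of $\HH$. Since $K$ is arbitrary, $U$ is finite in every sector.

Next, $\hat u$ is uniformly bounded on $|\xi|\ge r$ for each $r>0$. Indeed, suppose that $\hat u>K$ at a point of this set. By the maximum principle, $\hat u>K$ along a path going from this point to $I_j$. In one of the closed sectors, the part of this path in the annulus $r/2\le|\xi|\le r$ has circular projection of length at least $r/2n$. By Hall's lemma \cite[Chapter~12]{Dur}, its harmonic measure seen from a fixed point of the sector is at least $c(r)>0$. Hence $K\le C(r)$.

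The argument above now applies to $\hat u$ itself and shows that $U$ is harmonic in $\HH$. It is bounded at infinity and, by reflection, vanishes on $\R\setminus\{0\}$. Therefore $U=c\Im(-1/\xi)$ with $c>0$.

\emph{Step 3: the neighbourhood of infinity.} The function $\tilde u:=\arg\xi-\phi/M$ is constant on slits, has zero fluxes, and vanishes on the real axis outside a fixed interval. It converges to $-\arg(1+1/\xi)$, and its coefficient in front of $\Im(-1/\xi)$ at infinity is $\sum X/nM\to1$.

The bounds in $H^1_{\rm loc}$ provide arbitrarily large semicircles $|\xi|=r$ on which $\hat u$ and $\tilde u$ converge uniformly along a subsequence. Near the real axis they converge in $C^1$. Thus $\hat u=(c+O(1/r)+o(1))\tilde u$ on such a semicircle, and by the maximum principle everywhere outside it. It follows that the coefficient of $\hat u$ at infinity tends to $c$, and that $\int_{-\infty}^{-x}\partial_\perp\hat u\to c/x$ locally uniformly in $x>0$. All $c_t$ lie in a compact subset of $(0,\infty)$, and all but $o(M)$ of them tend to $1$. The lemma follows from \eqref{eq:green}.
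\end{proof}

\subsection{Proof of Theorem~\ref{thm:curve}(i)}
Let the $X(t,i)$ be independent Gamma variables with mean one and shape $\nu:=M/(\beta^2T)$. The density of $\log X$ is proportional to $e^{-\nu S}$, and $S\to\frac12n\beta^2T$ in probability.

Fix a finite set $F$ of indices. Condition on the leaf, on the piece, on the areas $a_j$ with $j\notin F$, and on the event $S\le n\beta^2T$. By Proposition~\ref{prop:liouville} and Lemma~\ref{lem:freq}, the conditional density of $(a_j)_{j\in F}$ is proportional to $e^{-\nu S}$ on a downward closed subset of the orthant. On this subset, $\nu\,\partial S/\partial a_{m,k}\to m/(\beta^2T)$ uniformly. With probability tending to one, $S\le\frac34n\beta^2T$ at its corner, so that it contains any fixed box for large $M$. Hence $(a_j)_{j\in F}$ converges in law to the stated independent exponential variables.

By the invariance principle, we may assume that the partial sums of $\log X$ converge uniformly to $\beta B_i(t)-\frac12\beta^2t$. The drift only rescales $w$ and does not affect the areas. We conclude by Section~\ref{sub:passage}.\qed

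\section{A variational principle in an arbitrary environment}\label{sec:VP}

From now on $n=T=N$. Large deviations are produced by environments with no stationarity, so we need a version of the variational principle of \cite{CKP} in which the surface tension depends measurably on the point. We construct it by a blow-up argument of the kind used in $\Gamma$-convergence. Gluing surfaces by maxima and minima is standard, cf.~\cite{She}.

\subsection{Preliminaries}
Consider all functions $\eta:[0,N]\times\{1,\dots,N\}\to\{0,1\}$ with a finite number $\mathsf j(\eta)$ of jumps, and let $|\eta|:=\sum_i\int\eta_i$.

\begin{lemma}\label{lem:tame}
There are constants $C_\delta$ such that, with probability at least $1-e^{-N^2}$,
\begin{equation}\label{eq:tame}
|W(\eta)|\le\delta\,(\mathsf j(\eta)+N^2)+C_\delta|\eta|\qquad\text{for all $\eta$ and all $\delta>0$.}
\end{equation}
\end{lemma}

\begin{proof}
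Expand the white noises $dB_i$ in the Haar basis. There are $2^lN^2$ standard Gaussian coefficients $\mathsf g$ at scale $2^{-l}$. By Chernoff's bound, with the required probability the following holds for all $l\ge0$: the sum of $(|\mathsf g|-l-1)_+$ over this scale is at most $CN^2$, and the noise averaged over intervals of length $2^{-l}$ has $L^2$ norm at most $C2^{l/2}N$. At scale $2^{-l}$, the function $\eta$ has at most $\mathsf j(\eta)$ nonzero coefficients, each bounded by $2^{-l/2}$. Hence, for every $l_0$,
\[
|W(\eta)|\le C2^{l_0/2}N|\eta|^{1/2}+C\sum\nolimits_{l\ge l_0}2^{-l/2}(l+1)(\mathsf j(\eta)+N^2).\qedhere
\]
\end{proof}

We call an environment satisfying \eqref{eq:tame} \emph{tame}. To each dyadic square $Q\subset[0,1]^2$ we attach a block of the environment, by recursively cutting a block of side $N'$ into four blocks of side $\lfloor N'/2\rfloor$. Let $Q_j(x)$ be the square of side $2^{-j}$ containing $x$.

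Put $\Phi_N(b):=N^{-2}R(Nb)$, and let $\Phi_{N,Q}$ be the same function for the block of $Q$ viewed as a torus. In a tame environment $\log\cZ(Nb)\le CN^2(1+|b_2|+e^{b_1})$. By convexity and Lemma~\ref{lem:ronkin},
\[
N^{-2}\log\cZ(Nb)=\Phi_N(b)+O(1/N),
\]
and similarly for each $Q$.

We also consider \emph{free} height functions on a block. These are subject to no periodicity, and only the rows between two lines of the block count. The \emph{$b$-weight} is the weight with the additional factor $\exp(b_1\#\{\text{beads}\}+b_2|\eta|)$. Let $\exp(N^2|Q|\Psi_{N,Q}(b))$ be the total $b$-weight of free height functions.

A sequence of tame environments is \emph{convergent} if $\Phi_{N,Q}$ and $\Psi_{N,Q}$ have limits $\Phi_Q$ and $\Psi_Q$ for all $Q$. These functions are convex and locally bounded, so every tame sequence has a convergent subsequence.

\subsection{Gluing}

\begin{lemma}\label{lem:glue}
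Let $f$ be a $C^1$ profile with $\nabla f\in[0,1/c]\times[c,1-c]$, and let $\theta>0$ be small. For each dyadic square $Q$ of side $\ell$ outside a set of area $\theta$, let $\mathcal H_Q$ be a set of free height functions on $Q$ whose profiles are within $\theta\ell/10$ of $f$, up to constants. In a tame environment, the periodic height functions whose profiles are within $C\theta$ of $f$ on $[0,1]^2$ have weight at least
\[
e^{-N^2(\omega(\theta)+o(1))}\prod\nolimits_Q\operatorname{weight}(\mathcal H_Q),
\]
where $\omega$ depends only on $c$ and $\beta$, and $\omega(\theta)\to0$ as $\theta\to0$. The same bound holds for the product of the weights if each $Q$ has its own affine function $f$ and is closed up into its own torus.
\end{lemma}

\begin{proof}
Let $(t,y)\in[0,\ell]^2$ be the local coordinates in a square, put $d:=\frac c2\min(y,\ell-y)$, and define
\begin{align*}
f_-&:=f+\theta x_1-\min(\theta t,\,d,\,\ell-t),\\
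f_+&:=f+\theta x_1+\min(\theta(\ell-t),\,d,\,t)-\theta\ell/4 .
\end{align*}
These are Lipschitz profiles with $\partial_1f_\pm\ge0$ and $\partial_2f_\pm\in[\frac c2,1-\frac c2]$. Changing their slopes by $O(1/N)$, we make their periods multiples of $1/N$. On each line $i$ and for each integer level $l$, put a bead independently and uniformly in an interval, of length depending only on $c$, on which $|Nf_\pm(\cdot/N,i/N)-l|<c/4$. This defines random periodic height functions $h_\pm=Nf_\pm(\cdot/N)+O(1)$.

Given $h_Q\in\mathcal H_Q$, choose its additive constant so that its profile is close to $f+\theta x_1+\theta(\ell/2-t)$. Put
\[
h:=\max\big(h_-,\min(h_Q,h_+)\big)\quad\text{on }Q,
\]
and $h:=h_-$ on the remaining squares. Near $\partial Q$ we have $h_+<h_-$, so $h$ is a periodic height function. On the inner square, at distance $2\theta\ell/c$ from $\partial Q$, we have $h=h_Q$.

The complement of the inner squares has area $O(\theta)$ and contains $O(\theta N^2)$ beads of $h$. Each of them comes from one of three sources, each source having a bounded density. The positions of the discarded beads of the $h_Q$ integrate to at most $e^{O(\theta N^2)}$. So the image of the reference measures on the $\mathcal H_Q$ and of the laws of $h_\pm$ has density at most $e^{O(\theta N^2)}$. Finally, \eqref{eq:tame} shows that $W$ changes by at most $(C\delta+CC_\delta\theta)N^2$ for every $\delta$. The second version is proved in the same way, by applying \eqref{eq:tame} to all squares at once.
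\end{proof}

\subsection{The local surface tension}

\begin{proposition}\label{prop:VP}
For each convergent sequence of environments there is a function $\Phi(x,b)$, convex in $b$, such that the following holds with $\sigma(x,\cdot):=\Phi(x,\cdot)^*$.

(i) For each $b$, both $\Psi_{Q_j(x)}(b)$ and $\Phi_{Q_j(x)}(b)$ converge to $\Phi(x,b)$ in $L^1(dx)$.

(ii) The $b$-weights of periodic height functions satisfy the large deviation upper and lower bounds with speed $N^2$ and the functional
\[
\cE_b(f):=\int\big(\sigma(x,\nabla f)-b\cdot\nabla f\big)dx,
\]
which is set to $+\infty$ unless $\nabla f\in L^1$. It has compact sublevel sets, and $\lim\Phi_N(b)=-\min\cE_b$.
\end{proposition}

\begin{proof}
We pass to further subsequences when needed. This is harmless since $\Phi$ will be determined by the $\Psi_Q$.

\emph{Step 1: construction and upper bound.} Let $w_Q$ be the limit of the least constant such that $|W|\le\#\{\text{beads}\}+w_QN^2|Q|$ for all free height functions on $Q$. By \eqref{eq:tame}, the functions $w_{Q_j(x)}$ are uniformly integrable, and hence so are the $\Psi_{Q_j(x)}(b)$.

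Cutting a block into four discards constraints and a set of size $O(N)$. By \eqref{eq:tame} with $\delta\to0$, the value $\Psi_Q(b)$ is at most the mean of the values for the four children. Likewise $\Phi_Q\le\Psi_Q$. Thus $\Psi_{Q_j(x)}(b)$ is a uniformly integrable submartingale, and we let $\Phi(x,b)$ be its limit.

Denote by $\Phi^0,\sigma^0$ the corresponding functions for $\beta=0$; they do not depend on $x$. With $w:=\liminf w_{Q_j}\in L^1$, we have
\begin{equation}\label{eq:dom}
\sigma^0(s)-s_1-w(x)\le\sigma(x,s)\le\sigma^0(s)+s_1+w(x).
\end{equation}
The construction of $h_\pm$ in Lemma~\ref{lem:glue} shows that $\sigma^0$ is finite in $\bS$.

Cutting into small squares shows that, for a continuous field $b(x)$, the integral of $\exp(N^2\int b\cdot\nabla f_h)$ against the weight is at most $\exp(N^2\int\Phi(x,b(x))dx+o(N^2))$. The conjugate of the functional $\int\Phi(x,b(x))dx$ is $\int\sigma(x,\nabla f)dx$. It is infinite on measures with a singular part because $\Phi(\cdot,b)\in L^1$ for all $b$. Chebyshev's inequality now gives exponential tightness and the upper bound in (ii). It gives the same bound for free height functions on any square.

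\emph{Step 2: nearly flat configurations.} Call a measurable field $s(x)$ \emph{attained} if the following holds for each $\delta>0$, all large $j$, and all $x$ outside a set of area $\delta$. The free height functions on $Q=Q_j(x)$ whose profiles are within $\delta2^{-j}$ of an affine function of slope $s(x)$ have weight at least $\exp(-N^2|Q|(\sigma(x,s(x))+\delta))$ for large $N$.

For almost every $b$, the gradient $s^b(x):=\nabla_b\Phi(x,b)$ exists almost everywhere. We claim that it is attained. Choose $j_0$ with $\int(\Phi(x,b)-\Psi_{Q_{j_0}(x)}(b))dx\le\epsilon$. By compactness, each square of level $j_0$ carries a profile $f$ all of whose neighbourhoods have the full $b$-weight on the exponential scale. The upper bound gives
\[
\int\big(\sigma(x,\nabla f)+\Phi(x,b)-b\cdot\nabla f\big)dx\le\epsilon .
\]
The integrand is nonnegative and vanishes only if $\nabla f=s^b$. So $\nabla f\to s^b$ in measure as $\epsilon\to0$.

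The function $f$ is monotone in both variables and Lipschitz in $x_2$, and $\nabla f\in L^1$. It is therefore continuous and almost everywhere differentiable, and weak convergence to $f$ is locally uniform. For $j\gg j_0$, let $\Psi'_Q\le\Psi_Q(b)$ be the exponential rate of the $b$-weight of height functions that are within $\delta2^{-j}/2$ of $f$ on a square $Q$ of level $j$. (Put $\Psi'_Q:=\Psi_Q(b)$ if $Q$ touches the grid of level $j_0$.) Cutting into squares gives $\int\Psi'_{Q_j(x)}dx\ge\int\Phi(x,b)dx-\epsilon$. Hence $\Psi'_{Q_j(x)}$ is close to $\Phi(x,b)$ in measure. By Egorov's theorem, $f$ is nearly affine on most squares of level $j$. This proves the claim.

\emph{Step 3: proof of (i).} We need a lower bound for $\Phi_{Q_j(x)}(b)$ in measure, for almost every $b$. On the set where $0<s^b_2<1$, it follows from Step 2 and the second version of Lemma~\ref{lem:glue}.

If $s^b_2(x)=0$, then $\Phi(x,b)=\Phi(x,b-le_2)$ for all $l>0$, by monotonicity and convexity. By \eqref{eq:tame},
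\[
0\le\int\Phi(x,b-le_2)dx\le\delta+\Phi^0\big(b+2\delta e_1+(C_\delta-l)e_2\big).
\]
Here $\Phi^0(b')=0$ if $e^{b'_1}+b'_2\le0$, since the paths with a given starting point then have total $b'$-weight at most one. Therefore $\Phi(x,b)=0\le\Phi_{Q_j(x)}(b)$ for almost all such $x$. The case $s_2^b(x)=1$ follows by exchanging $\eta$ and $1-\eta$ and comparing with the configuration $\eta\equiv1$.

\emph{Step 4: lower bound.} By (i) and \eqref{eq:MA}, $\MA(\sigma(x,\cdot))\ge\pi^2\mathrm{Leb}$ in $\bS$ for almost every $x$. In two dimensions this implies strict convexity, by a theorem of Alexandrov (see \cite{Fig}). Hence each $s\in\bS$ is a limit of slopes $s^b(x)$, with $b$ in a fixed countable dense set. It follows that every field with values in $\bS$ is attained. Lemma~\ref{lem:glue} then gives the lower bound near each smooth profile with gradient in $\bS$.

For a general $f$ with $\cE_b(f)<\infty$, we mollify $(1-\theta)f+\theta s_0\cdot x$. By \eqref{eq:dom} and Jensen's inequality for $\sigma^0$, the integrands are uniformly integrable, so $\cE_b$ converges as the mollification is removed. We then let $\theta\to0$ and use convexity.
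\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curve}(ii)]
The functions $\Phi_N(b)$ and $\Psi_N(b):=\Psi_{N,[0,1]^2}(b)$ are $(\beta/N)$-Lipschitz in the environment, and hence concentrated. Cutting into independent blocks of a fixed side $N'$ gives
\[
\limsup\nolimits_N\E\Psi_N(b)\le\E\Psi_{N'}(b+2\delta e_1)+\delta+C_{\delta,b}/N' .
\]
So $\E\Psi_N$ has a limit $\bar\Phi$. Almost surely, the environments form a convergent sequence with $\Phi(x,\cdot)=\bar\Phi$. By Proposition~\ref{prop:VP}(ii) and Jensen's inequality, $\Phi_N\to\bar\Phi$. The measure $\MA(\Phi_N^*)$ is the sum of $\pi^2\mathrm{Leb}$ and of the atoms $N^{-2}a_j$ at the points $j/N$. By the law of large numbers, $\MA(\bar\sigma)=(\pi^2+\alpha)\mathrm{Leb}$. In two dimensions, solutions with a smooth positive right-hand side are smooth \cite{Fig}.
\end{proof}

\section{A priori regularity theory for perturbed surface tensions}\label{sec:reg}

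In this section we show that, near the slope $s_0$, an atypical environment of small cost essentially translates the surface tension, and we estimate this translation sharply.

\subsection{The cost of a surface tension}

\begin{definition}\label{def:J}
Given a convex function $\Phi$ on $\R^2$, let $\fm:=\MA(\Phi^*)-\MA(\bar\sigma)$ in $\bS$. The cost $J(\Phi)$ is the least $J\in[0,\infty]$ such that
\begin{gather}
\sup|\Phi-\bar\Phi|\le\beta\sqrt{2J},\label{eq:Ja}\\
\int\psi\,d\fm\le J-\int\big(\alpha\psi+\log(1-\alpha\psi)\big)ds\quad\text{for all $\psi\in C_c(\bS)$ with $\alpha\psi<1$.}\label{eq:Jb}
\end{gather}
\end{definition}

The cost is lower semicontinuous, and \eqref{eq:Ja} implies the same bound for $\Phi^*-\bar\sigma$.

\begin{lemma}\label{lem:cost}
Let $I<1$ and let $E_N$ be events of probability at least $e^{-N^2(I+o(1))}$. Along a subsequence, they contain events with the same property that consist of tame environments and on which all $\Phi_{N,Q}$ and $\Psi_{N,Q}$ converge uniformly. The limit satisfies
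\[
J(\lim\Phi_N)\le I\qquad\text{and}\qquad\int J(\Phi(x,\cdot))\,dx\le I .
\]
\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{lem:tame} and compactness. The event that $\Phi_{N,Q}$ is $o(1)$-close to $\Phi_Q$ has probability at most $\exp(-N^2|Q|J(\Phi_Q)+o(N^2))$. For \eqref{eq:Ja} this is Gaussian concentration, and for \eqref{eq:Jb} it is Chernoff's bound for the exponential variables of Theorem~\ref{thm:curve}(i). Since disjoint blocks are independent, $\int J(\Phi_{Q_j(x)})dx\le I$ for all $j\ge0$. We conclude by Proposition~\ref{prop:VP}(i) and Fatou's lemma.
\end{proof}

\subsection{Linearization of the Monge--Amp\`ere equation}
In the matching problem, this linearization was proposed in \cite{CLPS}, and it was made quantitative by a Campanato iteration in \cite{GHO}. We follow the scheme of \cite{GHO}, using the divergence structure of the equation in two dimensions.

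Move the origin of slopes to $s_0$. The operator $\cL:=\cof D^2\bar\sigma:D^2$ is elliptic and symmetric, and annihilates affine functions. Let $\Gamma$ be the gradient of a fundamental solution with respect to its pole, so that $\nabla v(0)=\int\Gamma\,\cL v$ for test functions $v$ supported near $0$. The usual parametrix construction gives
\[
\Gamma(s)=-\frac{\sA s}{2\pi\kappa\;s\cdot\sA s}+O\Big(\log\frac1{|s|}\Big),\qquad|D^l\Gamma(s)|\le C_l|s|^{-1-l}.
\]
Fix a small $r_1$. Let $K_r$ be the product of $\Gamma$ and a standard cutoff that is supported in $r/2\le|s|\le r_1$ and equals one for $r\le|s|\le r_1/2$. In the coordinates $\sA^{1/2}s$ one computes
\begin{equation}\label{eq:KK}
\kappa^{-2}\int\alpha^2\,(u\cdot K_r)(u'\cdot K_r)\,ds=\varsigma\,\langle u,u'\rangle\log\frac1r+O(|u||u'|),
\end{equation}
where
\begin{equation}\label{eq:varsigma}
\varsigma:=\frac{\alpha(s_0)^2}{4\pi\kappa^4}=\frac{(1-(1-\tau)^2)^2}{4\pi}=\frac{\cA(\tau)}{2\pi}.
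\end{equation}

\begin{proposition}\label{prop:lin}
There are constants $C_0,J_0>0$ such that the following holds. Let $J=J(\Phi)<\infty$ and $r_0:=C_0\sqrt J$. Put
\[
\zeta(\Phi):=-\sA^{-1}\int K_{r_0}\,d\fm\quad\text{if }0<J\le J_0,
\]
and $\zeta(\Phi):=0$ otherwise. Then, for each small $\delta$, all $|s-s_0|\le\delta$ and all $b\in\partial\Phi^*(s)$,
\begin{equation}\label{eq:lin}
|b-b_0-\sA(s-s_0-\zeta)|\le C\delta|s-s_0|+C_\delta\sqrt J .
\end{equation}
Moreover, for $J\le J_0$,
\begin{equation}\label{eq:zeta}
|\zeta|\le\sqrt{\varsigma J\log(1/J)}+C\sqrt J .
\end{equation}
\end{proposition}

\begin{proof}
If $J=0$ or $J>J_0$, then \eqref{eq:lin} follows from \eqref{eq:Ja} and convexity. Assume that $0<J\le J_0$, and put $\sigma:=\Phi^*$ and $v:=\sigma-\bar\sigma$. Then
\begin{equation}\label{eq:eqv}
\fm=\cL v+\Det D^2v,\qquad\int\psi\Det D^2v=-\tfrac12\int\cof D^2\psi\,\nabla v\cdot\nabla v .
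\end{equation}
These identities and the integrations by parts below are justified by mollifying $\sigma$. They are unchanged if an affine function is added to $v$.

We have two a priori bounds. Integration by parts and convexity give $\int_{B_{r_1}}|\nabla v|^2\le C\sup|v|\le C\sqrt J$. Next, let $\psi$ be $1$-Lipschitz and supported in $B_r$, where $r_0\le r\le r_1$. Applying \eqref{eq:Jb} to $\pm\sqrt Jr^{-2}\psi$, we get
\begin{equation}\label{eq:W1}
\Big|\int\psi\,d\fm\Big|\le C\sqrt J\,r^2 .
\end{equation}

\emph{Step 1: decay of the excess.} Let $p_r$ be the mean of $\nabla v$ over $B_r$, and $E(r)$ the mean of $|\nabla v-p_r|^2$. Put
\[
\bar E(r):=\epsilon r_0\big(r^{5/4}+r_0^{1/4}r^{3/4}\big)\le2\epsilon r_0r,\qquad r_0\le r\le r_1 .
\]
We claim that one can choose a small $\theta$, then a small $\epsilon$, and then a large $C_0$, so that $E(r)\le\bar E(r)$ implies $E(\theta r)\le\theta^{3/2}\bar E(r)$.

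Subtract an affine function from $v$ so that $v$ and $\nabla v$ have mean zero on $B_r$. Set $\mu:=\bar E^{1/2}/r\le\sqrt{2\epsilon}$ and $\tilde v(s):=v(rs)/(r\bar E^{1/2})$. Then $\tilde v$ is bounded in $H^1(B_1)$ and $\tilde v+C|s|^2/\mu$ is convex. If $|\nabla\tilde v|=K$ at a point of $B_{1/2}$, monotonicity of the gradient gives $|\nabla\tilde v|\ge K/2$ in a circular sector of radius $c\min(\mu K,1)$. Hence
\begin{equation}\label{eq:sup}
|\tilde v|+|\nabla\tilde v|\le C\mu^{-1/2}\quad\text{in }B_{1/2}.
\end{equation}
The rescaled equation \eqref{eq:eqv} reads $\dv(\mathsf M\nabla\tilde v)=\tilde\fm$, where
\[
\mathsf M:=\cof D^2\bar\sigma+\tfrac\mu2\cof D^2\tilde v=\tfrac12\cof(D^2\bar\sigma+D^2\sigma)\ge c\,\mathrm{Id},
\]
and $\mathsf M$ is divergence free. By \eqref{eq:W1}, the norm of $\tilde\fm$ in the dual of Lipschitz functions, multiplied by $\mu^{-1/2}$, is at most $C\sqrt J\bar E^{-3/4}r^{1/2}\le CC_0^{-1}\epsilon^{-3/4}$.

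Consider a sequence of such situations in which $\epsilon\to0$ and $C_0^{-1}\epsilon^{-3/4}\to0$. A subsequence of the $\tilde v$ converges in $L^2$. By \eqref{eq:eqv}, the limit solves a linear elliptic equation with smooth coefficients. So it is within $C\theta^2$ of an affine function $l$ on $B_{2\theta}$. Take a cutoff $\chi$ between $B_\theta$ and $B_{2\theta}$, and test the equation with $\chi^2\hat v$, where $\hat v:=\tilde v-l$. This gives
\begin{multline*}
c\int\chi^2|\nabla\hat v|^2\le-\int\chi^2\hat v\,d\tilde\fm+\frac12\int\hat v^2\cof D^2\bar\sigma:D^2(\chi^2)\\
-\frac\mu2\int\hat v\,\cof D^2(\chi^2)\nabla\hat v\cdot\nabla\hat v .
\end{multline*}
The first and the last terms on the right tend to zero by \eqref{eq:sup}. Thus $E(\theta r)\le(C\theta^2+o(1))\bar E(r)$, which proves the claim.

For large $C_0$ we have $E(r_1)\le\bar E(r_1)$. By induction, $E(r)\le C\bar E(r)$ for all $r\in[r_0,r_1]$. Summing over scales gives $|p_r-p_{r_0}|\le C\sqrt{r_0r}$. Together with \eqref{eq:sup}, this yields
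\begin{equation}\label{eq:osc}
|\nabla v(s)-p_{r_0}|\le C\big(r_0+r_0^{1/4}|s|^{3/4}\big),\qquad|s|\le r_1/2 .
\end{equation}

\emph{Step 2: identification of $p_{r_0}$.} Test \eqref{eq:eqv} with $K_{r_0}$. A dyadic decomposition of this kernel bounds the quadratic term by $C\sum E(r)/r\le Cr_0$. In $\int v\,\cL K_{r_0}$, the outer cutoff contributes $O(\sup|v|)$. The inner cutoff returns the gradient of an affine function exactly, so it contributes $p_{r_0}+O(E(r_0)^{1/2})$. Hence $p_{r_0}=-\sA\zeta+O(r_0)$. Now \eqref{eq:lin} follows from \eqref{eq:osc} and Young's inequality.

Finally, apply \eqref{eq:Jb} to $\psi=-\kappa^{-1}u\cdot K_{r_0}$ with $|u|\ll r_0$. By \eqref{eq:KK},
\[
\langle u,\zeta\rangle\le J+\tfrac14\varsigma|u|^2\big(\log(1/J)+C\big)\big(1+C|u|/r_0\big).
\]
Taking $u$ parallel to $\zeta$, with $|u|^2=4J/(\varsigma\log(1/J))$, we obtain \eqref{eq:zeta}.
\end{proof}

\section{Large deviations of the height function}\label{sec:LD}

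In this section $\cE:=\cE_{b_0}$. For a convergent sequence of environments we write $J(x):=J(\Phi(x,\cdot))$ and $\zeta(x):=\zeta(\Phi(x,\cdot))$.

\subsection{Linear response}
The next lemma says that, at small cost, the gradient of a near-minimizer is close in a weak sense to the projection of $s_0+\zeta$ onto gradient fields.

\begin{lemma}\label{lem:response}
Let $\int J(x)dx\le I$ and $\cE(f)\le\min\cE+I$, and put $\Theta:=I\log(1/I)$. Let $u=\nabla G$ for a smooth profile $G$. As $I\to0$ and $\sqrt\Theta\,\|u\|_\infty/\|u\|_2\to0$, one has uniformly
\[
\int\langle u,\nabla f-s_0-\zeta\rangle\,dx=o\big(\|u\|_2\sqrt\Theta\,\big).
\]
\end{lemma}

\begin{proof}
Subtracting linear functions, we may assume that $s_0=0$ and $b_0=0$. We also assume that $\|u\|_2=1$. By \eqref{eq:zeta} and concavity, $\int|\zeta|^2\le C\Theta$. Moreover,
\[
\sigma(x,s)-\sigma(x,0)\ge c\min(|s|^2,|s|)-C(|\zeta(x)|^2+J(x)).
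\]
For small $s$ this follows by integrating \eqref{eq:lin}, and for other $s$ it follows from \eqref{eq:Ja}. Comparing $f$ with the zero profile, we get $\int\min(|\nabla f|^2,|\nabla f|)\le C\Theta$. Fix a small $\delta$ and let $\mathcal B:=\{|\nabla f|>\delta\}$. Then $\int_{\mathcal B}(1+|\nabla f|)\le C_\delta\Theta$.

Put $t:=\sqrt I$ and $\theta:=t\|u\|_\infty/\delta$, so that $\theta\to0$ and $\theta\Theta=o(t\sqrt\Theta)$. Consider the competitor $f':=(1-\theta)f-tG$. Its gradient is a convex combination of $\nabla f$ and the vector $-tu/\theta$, which has norm at most $\delta$. On $\mathcal B$, convexity and \eqref{eq:Ja} give
\[
\sigma(x,\nabla f)-\sigma(x,\nabla f')\ge\theta\big(\sigma(x,\nabla f)-\sigma(x,-tu/\theta)\big)\ge-C\theta(1+J(x)).
\]
Outside $\mathcal B$ we have $|\nabla f'|\le\delta$, and the same difference is at least $b'\cdot(\theta\nabla f+tu)$, where $b'\in\partial\sigma(x,\nabla f')$. We insert \eqref{eq:lin} and integrate:
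\[
I\ge\cE(f)-\cE(f')\ge\kappa t\int_{\mathcal B^c}\langle u,\nabla f-\zeta\rangle\,dx-C\delta t\sqrt\Theta-o(t\sqrt\Theta).
\]
The integral of $|\langle u,\nabla f-\zeta\rangle|$ over $\mathcal B$ is at most $C_\delta\|u\|_\infty\Theta=o(\sqrt\Theta)$, and $I/t=o(\sqrt\Theta)$. Since $\delta$ is arbitrary, this gives one inequality. The other follows by replacing $u$ with $-u$.
\end{proof}

\subsection{Linear statistics}

\begin{proposition}\label{prop:stat}
Let $u=\nabla G$, where $G$ is a smooth profile depending on $\eps$, and put $D(f):=\int\langle u,\nabla f-s_0\rangle$.

(i) If $\|u\|_\infty\to0$, then almost surely $\mu_N(D\ge\|u\|_2^2)\approx\exp(-\frac12N^2\kappa\|u\|_2^2)$.

(ii) Put $\Lambda:=\varsigma\int|u|^2\log(1/|u|)dx$ and assume that
\begin{equation}\label{eq:cond}
\|u\|_\infty\log(1/\|u\|_2)\to0,\qquad\Lambda\asymp\|u\|_2^2\log(1/\|u\|_2)\to0 .
\end{equation}
Then $\E\mu_N(D\ge\Lambda)\approx\exp(-\frac12N^2\Lambda)$.

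Both claims remain true if the threshold is multiplied by $1+o(1)$.
\end{proposition}

\begin{proof}
(i) We apply Proposition~\ref{prop:VP} with $\sigma(x,\cdot)=\bar\sigma$. The profiles $s_0\cdot x+(1+\delta)G$ give the lower bound. The upper bound follows from the inequality $\bar\sigma(s)\ge(b_0+\sA u)\cdot s-\bar\Phi(b_0+\sA u)$ and the Taylor expansion of $\bar\Phi$ at $b_0$.

(ii) By \eqref{eq:cond}, Lemma~\ref{lem:response} applies with $I=\Lambda$, and its error term is $o(\Lambda)$. Also, $\|u\|_2\sqrt\Lambda=o(\Lambda)$.

\emph{Upper bound.} Suppose that $\E\mu_N(D\ge\Lambda)\ge e^{-N^2I_0}$ along a subsequence, with $I_0\le\Lambda$. Then $\mu_N(D\ge\Lambda)\ge\frac12e^{-N^2I_0}$ with probability at least $\frac12e^{-N^2I_0}$. Lemma~\ref{lem:cost} and Proposition~\ref{prop:VP} provide a limiting environment with $\int J\le I_0$, and a profile $f$ with $D(f)\ge\Lambda$ and $\cE(f)\le\min\cE+I_0$. By Lemma~\ref{lem:response},
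\[
(1-o(1))\Lambda\le\int|u||\zeta|\,dx .
\]
We now use \eqref{eq:zeta}. Its term $C\sqrt J$ contributes $O(\|u\|_2\sqrt\Lambda)$, and so does the set where $J\le|u|^2$. Elsewhere $\log(1/J)\le2\log(1/|u|)$, and the Cauchy--Schwarz inequality bounds the contribution by $\sqrt{2\Lambda I_0}$. Hence $I_0\ge(\frac12-o(1))\Lambda$.

\emph{Lower bound.} It suffices to prove it along some subsequence of any given sequence of $N$. Approximate $u$ by constants $u_Q$ on the dyadic squares of a level so fine that the errors caused by this are $o(\Lambda)$. We view the block of each $Q$ as a separate torus, of side $N'$, and bias its spectral curve. Put
\[
\psi:=-\kappa^{-1}u_Q\cdot K_r,\qquad r:=|u_Q|\sqrt{\log(1/|u_Q|)},
\]
with $\psi:=0$ if $u_Q=0$. Note that $\sup|\psi|\to0$ as $\eps\to0$.

Multiply the mean of each area $a_j$ by $1+(\alpha\psi)(j/N')$. Cram\'er's change of measure gives events of probability $\exp(-N'^2(I_Q+o(1)))$ on which $\MA(\Phi_{N,Q}^*)-\MA(\bar\sigma)\to\alpha^2\psi\,ds$. Here, by \eqref{eq:KK},
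\[
I_Q=\int\big(\alpha\psi-\log(1+\alpha\psi)\big)ds=(\tfrac12+o(1))\,\varsigma|u_Q|^2\log(1/|u_Q|).
\]
Shrink these events as in Lemma~\ref{lem:cost}. The limit $\Phi_Q$ has cost at most $I_Q$, and the test function $\psi/(1+\alpha\psi)$ in \eqref{eq:Jb} shows that its cost equals $I_Q$. Thus $r_0\asymp r$, and \eqref{eq:KK} gives
\[
\zeta(\Phi_Q)=\zeta_Q+o(|\zeta_Q|),\qquad\zeta_Q:=\varsigma\,u_Q\log(1/|u_Q|).
\]

We next transfer this information from the torus to the local field $\zeta(x)$, which does not depend on how the block is glued. By Proposition~\ref{prop:VP}(ii), the mean slope $\bar s$ of a minimizer of $\cE$ on the small torus satisfies $b_0\in\partial\Phi_Q^*(\bar s)$. By \eqref{eq:Ja} and \eqref{eq:lin}, $\bar s=s_0+\zeta_Q+o(|\zeta_Q|)$. Apply Lemma~\ref{lem:response} on the small torus, with linear functions $G$. Since $I_Q\log(1/I_Q)\asymp|\zeta_Q|^2$, we obtain
\begin{equation}\label{eq:meanzeta}
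|Q|^{-1}\int_Q\zeta(x)dx=\zeta_Q+o(|\zeta_Q|),
\end{equation}
uniformly in $Q$ as $\eps\to0$.

Now require that all these independent events occur and that the whole environment is tame. This has probability at least $\exp(-N^2\sum|Q|I_Q-o(N^2))$, and $\sum|Q|I_Q=(\frac12+o(1))\Lambda$. For every convergent sequence of such environments, the function $\Phi(x,\cdot)$ on $Q$ coincides with that of the small torus, because it is determined by arbitrarily small blocks. By Lemma~\ref{lem:response} and \eqref{eq:meanzeta}, each minimizer $f$ of $\cE$ satisfies
\[
D(f)=\sum|Q|\langle u_Q,\zeta_Q\rangle+o(\Lambda)=(1+o(1))\Lambda .
\]
By Proposition~\ref{prop:VP}, for each $\delta>0$ and small $\eps$ we have $\mu_N(D\ge(1-\delta)\Lambda)\to1$ uniformly on our event.

Multiplying $u$ by a constant close to one completes the lower bound. The same rescaling gives the last assertion of the proposition.
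\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
For part (iii), apply Proposition~\ref{prop:stat} with $u=(\eps/\|\nabla G\|_2^2)\nabla G$ and with $u=(\eps/V)\nabla G$, and recall \eqref{eq:varsigma}.

For parts (i) and (ii), put $L:=\log(r/\eps)\asymp\log(1/\eps)$ and $\varrho:=\eps/\sqrt L$. Let $\varphi_x^\pm$ be a standard mollifier of radius $\varrho$ centred at $x\pm2\varrho e_1$, and define $\varphi^\pm_y$ similarly. The profile $f_h$ is nondecreasing in the first variable and $1$-Lipschitz in the second. Hence, with $\tilde f(x'):=f_h(x')-s_0\cdot x'$,
\[
\int_{\R^2}\tilde f\,(\varphi_y^--\varphi_x^+)-C\varrho\le D\le\int_{\R^2}\tilde f\,(\varphi_y^+-\varphi_x^-)+C\varrho,
\]
where $\varrho=o(\eps)$.

Each of these two integrals equals $\int\langle\nabla G,\nabla\tilde f\rangle$ for a smooth profile $G$. Namely, $G$ is the periodic potential of the difference of the mollifiers for the operator $-\kappa^{-1}\dv(\sA\nabla\,\cdot)$, plus a linear function of slope $O(r)$. An area-preserving linear change of coordinates turns this operator into minus the Laplacian. In the new coordinates, let $d$ be the distance to $\{x,y\}$ on the torus. Then
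\[
|\nabla G|=\frac{1+o(1)}{2\pi d}\quad\text{for }\varrho\ll d\ll r,\qquad|\nabla G|\le C\min\Big(\frac1\varrho,\frac1d,\frac r{d^2}\Big)\quad\text{everywhere.}
\]

In particular, $\|\nabla G\|_2^2\sim L/\pi$. For $u:=(\eps/\|\nabla G\|_2^2)\nabla G$ we have $\|u\|_\infty=O(L^{-1/2})$. Proposition~\ref{prop:stat}(i) gives the rate $\pi\kappa\eps^2/2L=\eps^2/2V_{\rm th}$, which proves (i).

For (ii), note that $V=\varsigma L^2/2\pi$ and take $u:=(\eps/V)\nabla G$. Then $\|u\|_\infty=O(L^{-3/2})$ and
\[
\Lambda\sim\varsigma\,\frac{\eps^2}{V^2}\cdot2\int_\varrho^r\log\frac{Vt}{\eps}\;\frac{dt}{2\pi t}\sim\varsigma\,\frac{\eps^2}{V^2}\cdot\frac{L^2}{2\pi}=\frac{\eps^2}{V}.
\]
So \eqref{eq:cond} holds. Up to factors $1+o(1)$ in the threshold, the event $D\ge\eps$ is the event of Proposition~\ref{prop:stat}(ii). Its rate is $\Lambda/2\sim\eps^2/2V$.\qed

\subsection{Discussion}
The proof locates the origin of super-roughness. To raise a point by $\eps N$, the environment at macroscopic distance $d$ from it biases the holes of its local spectral curve at all distances between $\eps/d$ and $1$ from $s_0$. Each dyadic pair of these two distances contributes equally. The pairs fill a triangle, whose area is the squared logarithm.

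The amplitude has a simple meaning in terms of t-embeddings. For a periodic weighted graph, the periodic t-embeddings with a bounded origami map are parametrized by the interior of the amoeba \cite{KLRR}. By Theorem~\ref{thm:curve}, near the field $b_0$ the amoeba of a large random torus fills only the fraction $\pi^2/\kappa^2=(1-\tau)^2$ of the plane. The rest consists of microscopic gaseous holes, and $\cA(\tau)$ is one half of the square of their density.

Two questions remain open. The first is to prove \eqref{eq:pred} for the variance, which seems to require a version of Lemma~\ref{lem:response} for deviations of logarithmic size. The second is the universality of $\cA$. Our formula tends to $\frac12$ as $\tau\to1$, whereas the most recent ground state estimate quoted in \cite{PRLSW}, obtained for another model of the same class, is $0.39$. We do not know whether this difference is a finite-size effect.

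\end{document}
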